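\documentclass[aps,pra,preprint]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\E}{{\cal E}}
\newcommand{\N}{{\cal N}}
\newcommand{\D}{{\cal D}}
\newcommand{\M}{{\cal M}}
\newcommand{\one}{{\bf 1}}
\newcommand{\re}{{\rm Re}\,}

\begin{document}

\title{Exact saturation of ferromagnetism in a dilute Bose gas with spin and quadrupole interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the exact ground states of a homogeneous three-dimensional gas of bosons with spin. The potentials in the collision channels are bounded, repulsive and of finite range, and no sign is prescribed for the exchange interaction. For spin-1 atoms we prove that, below a density independent of the volume, every ground state has the maximal total spin if the singlet scattering length $a_0$ exceeds the quintet one $a_2$. No ground state has the maximal spin if $a_0<a_2$. For the SU(3) symmetric interaction we find all ground states, for either sign of the exchange. In the ferromagnetic and SU(3) symmetric cases the ground states factorize exactly into a spin state and the ground state of a spinless gas. Analogous statements hold for any integer spin. Neither the Bogoliubov approximation nor the existence of a condensate is assumed.
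\end{abstract}

\maketitle

\section{Introduction}

The magnetism of bosons with spin-independent forces is well understood. Their lowest orbital wave function is positive and hence symmetric, so that a fully polarized state is always among the ground states \cite{Suto,EL}.

Real atoms interact differently in different spin channels. For spin 1, mean-field theory predicts a ferromagnet if the scattering lengths obey $a_0>a_2$, and a polar state if $a_0<a_2$ \cite{Ho,Ohmi}. Peletminskii, Peletminskii and Slyusarenko \cite{PPS} pointed out that a potential of finite range also involves the quadrupole degrees of freedom. They treated the SU(3) symmetric Hamiltonian in the Bogoliubov approximation and found the ferromagnetic phase to be favoured in a magnetic field. This analysis was later extended to unequal spin and quadrupole couplings \cite{Bul1,Bul2}. Fluctuation corrections are known for contact interactions \cite{Uchino}, and the minimizers of spinor Gross--Pitaevskii functionals have been studied rigorously \cite{LinChern,Class}. All these works start from a condensate and an approximate energy.

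Exact results for spin-dependent forces rest on sign conditions. Katsura and Tasaki \cite{KT} proved saturated ferromagnetism of spin-1 lattice bosons when the bilinear exchange is ferromagnetic at every distance, and stated the continuum analogue. Yang and Katsura \cite{YK} treated the spin-2 model with on-site interaction. The condition $a_0>a_2$ implies no such pointwise sign. It allows the singlet and quintet potentials to cross, and it says nothing about the third channel, in which the exchange may be antiferromagnetic. Moreover, spin waves are gapless, so that reducing the total spin by one unit costs a vanishing energy in a large system. No asymptotic expansion of the energy density can therefore decide whether the spin is saturated.

In this paper we prove that the scattering-length criterion is exact at small fixed density, in arbitrarily large volumes. We also determine all ground states of the dilute SU(3) symmetric model of Ref.~\cite{PPS}. To our knowledge, exact saturation in a spinor Bose gas at fixed density has not been established before without a sign condition on the exchange. The principle of the proof is to bound every error by the number of nearby pairs with misaligned spins, however small that number is, and never by the volume.

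We use several classical ideas: the IMS localization formula \cite{CFKS}, the division into Neumann boxes \cite{LY}, Schr\"odinger inequalities for reduced densities \cite{HO}, and Feynman's observation that filling a node lowers the energy of bosons \cite{Feynman}. The main new tools are Lemma 2, which fills nodes throughout the volume at once, and Lemma 3, in which spin conservation closes the Schr\"odinger inequality for misaligned pairs.

\section{Formulation of the problem and statement of the result}

Consider $N$ bosons of integer spin $f\geq1$ in a periodic cube $\Lambda$ of side $L$, with density $\rho=N/L^3$. We set $\hbar^2/2m=1$ and take the range of the forces as the unit of length. The Hamiltonian of $n$ atoms is
\begin{equation}\label{H}
H_n=-\sum_{i=1}^n\Delta_i+\sum_{i<j}V_{ij},\qquad V_{ij}=\sum_{S=0}^{2f}V_S(x_i-x_j)\,\Pi^S_{ij},
\end{equation}
where $\Pi^S_{ij}$ projects onto total spin $S$ of the pair. Its lowest eigenvalue is $E_n$. We assume that all $V_S$ are bounded, radial, nonnegative and zero for $|x|>1$, and that $\int V_S>0$ for even $S$. The scattering lengths are defined by
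\begin{equation}\label{a}
8\pi a_S=\min_{\psi(\infty)=1}\int_{\mathbb R^3}\left(2|\nabla\psi|^2+V_S\psi^2\right).
\end{equation}
The minimizer $\psi_S$ is positive and radial, and $(-2\Delta+V_S)\psi_S=0$.

For $f=1$, Eq.~(\ref{H}) is the model of Ref.~\cite{PPS}. In terms of its potential, spin and quadrupole interactions $U(x)$, $J(x)$, $K(x)$,
\begin{equation}\label{UJK}
V_0=U-2J+\tfrac{10}3K,\qquad V_1=U-J-\tfrac53K,\qquad V_2=U+J+\tfrac13K.
\end{equation}
The SU(3) symmetric case $J=K$ means $V_0=V_2$.

Put $v=V_{2f}$, and let $H^0$ be the $N$-particle Hamiltonian with the spin-independent potential $v$. On scalar functions of arbitrary permutation symmetry, $H^0$ has a unique ground state $\Psi_0$, which is positive, symmetric and continuously differentiable. Its energy is denoted by $E^0$.

{\bf Theorem.} {\it There is $\rho_0>0$, depending only on $f$ and the potentials, such that the following holds for $\rho\leq\rho_0$ and all $L\geq1/\rho$.

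{\rm(a)} If $a_S>a_{2f}$ for all even $S<2f$, then $E_N=E^0$. The ground states are exactly the vectors $\Psi_0\otimes\chi$, where $\chi$ has total spin $fN$.

{\rm(b)} If $V_S=v$ for all even $S$, then $E_N=E^0$. The ground states are exactly the vectors $\Psi_0\otimes\chi$, where $\chi$ is any symmetric spin state.

{\rm(c)} If $a_S<a_{2f}$ for all even $S<2f$, then $E_N<E^0$, and no ground state has total spin $fN$.}

To measure the misalignment of two spins, let $P_{ij}=\sum_{S\,{\rm odd}}\Pi^S_{ij}$ be the projection onto antisymmetric spin states, and let
\begin{equation}\label{Q}
Q_{ij}=f^2-{\bf S}_i\cdot{\bf S}_j .
\end{equation}
In proving part (b) we shall instead use $Q_{ij}=P_{ij}$, and only for the interaction $V_{ij}=v(x_i-x_j)(1-P_{ij})$. Lemmas 1--5 cover both choices, because they rely only on the following properties.

(Q1) $Q_{ij}=\sum_Sq_S\Pi^S_{ij}$, where $q_S=0$ or $q_S\geq1$. If $q_S=0$, then $S$ is even and $V_S=v$. In particular, $P_{ij}\leq Q_{ij}$.

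(Q2) $Q_{kj}+Q_{lj}$ commutes with $V_{kl}$.

(Q3) $Q_{ij}\leq C(Q_{ik}+P_{jk})$.

The last property holds because conjugation by the spin exchange $1-2P_{jk}$ turns $Q_{ik}$ into $Q_{ij}$.

A fully polarized trial state gives $E_N\leq E^0$. If a ground state $\Psi$ satisfies $Q_{12}\Psi=0$, then $H_N\Psi=H^0\Psi$ by (Q1). Hence $E_N=E^0$ and $\Psi=\Psi_0\otimes\chi$ with $Q_{ij}\chi=0$ for all pairs. Conversely, every such product has energy $E^0$. These $\chi$ are the states of total spin $fN$ for the choice (\ref{Q}), and the symmetric states for $Q=P$. Our task is thus to decide whether $Q_{12}\Psi$ vanishes.

Below, $c$ and $C$ are positive constants independent of $\rho$ and $L$, and $\rho$ is taken small after all other constants have been fixed. We write $X[\Phi]=\langle\Phi,X\Phi\rangle$ for a quadratic form, $\one(\cdot)$ for an indicator, and $r_{ij}=|x_i-x_j|$ for the periodic distance. In inequalities between forms, $g|\nabla_k|^2$ means $\int g|\nabla_k\Phi|^2$. We fix $\zeta$, the square of a smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

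\section{Local energy estimates for a dilute Bose gas with internal degrees of freedom}

{\bf Chemical potential.} Let $B$ be a cube of side $\ell\geq4$ and $\nu_B$ the number of atoms in it. The Appendix shows that
\begin{equation}\label{box}
\sum_k\one(x_k\in B)|\nabla_k|^2+\sum_{k<l}\one(x_k,x_l\in B)V_{kl}\geq c\,\nu_B\min(\nu_B/\ell^3,1)\,\one(\nu_B\geq2).
\end{equation}
Put $\mu_n=E_n-E_{n-1}$. Separating the energy of one atom in a ground state gives $\mu_n\geq E_n/n\geq0$. Thus, Eq.~(\ref{box}) with $B=\Lambda$ yields $\mu_n\geq\mu_-\equiv c\rho$ for $n\geq N/2$.

Next, let $\hat a$ annihilate an atom with zero momentum and a fixed spin state. In a ground state of $H_n$,
\[
Cn/L^3\geq\langle[\hat a,[H,\hat a^\dagger]]\rangle\geq\mu_{n+1}\langle\hat a^\dagger\hat a+1\rangle-\mu_n\langle\hat a^\dagger\hat a\rangle,
\]
where $H=\oplus_nH_n$. Since $\mu_1=0$, induction gives $\mu_n\leq C\rho$ for $n\leq N$.

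We now fix a length $R$ such that $L/R$ is an integer and $24\pi^2\leq\mu_-R^2\leq96\pi^2$. It is of the order of the healing length. The density is of order $R^{-2}$, and a cube of side $R$ typically contains of order $R$ atoms.

{\bf Localization.} Let $0\leq\theta\leq1/2$ be a function on $\Lambda$ with $\sqrt\theta$ Lipschitz, and $\theta_k=\theta(x_k)$. For a state $\Phi$ of $n\leq N$ atoms,
\begin{align}
(H_n-E_n)[\Phi]\geq{}&\sum_k\int\Big\{\theta_k|\nabla_k\Phi|^2+\tfrac12\nabla\theta_k\cdot\nabla_k|\Phi|^2-\big(\tfrac12|\nabla\theta_k|^2+C\rho\,\theta_k\big)|\Phi|^2\Big\}\nonumber\\
&+\sum_{k<l}\big(\max(\theta_k,\theta_l)V_{kl}\big)[\Phi].\label{loc}
\end{align}
To see this, apply the IMS formula to the partition of unity $\prod_{k\in I}\sqrt{\theta_k}\prod_{k\notin I}\sqrt{1-\theta_k}$, where $I\subset\{1,\dots,n\}$. In each term, keep the kinetic energy of the atoms in $I$ and the interaction of all pairs meeting $I$. The term is symmetric in the other atoms, whose Hamiltonian is at least $E_{n-|I|}\geq E_n-C\rho|I|$. Summing over $I$ and using $|\nabla\sqrt{1-\theta}|^2\leq|\nabla\theta|^2/2$ gives Eq.~(\ref{loc}).

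We use this inequality to control the surroundings of a point $x$. Let
\[
w(x)=e^{-|x|/R},\qquad\N_x=\sum_kw(x_k-x),\qquad\E=H_n-E_n+R^{-2}.
\]
Let $n_x^r$ be the number of atoms within distance $r\geq1$ of $x$, and $B_x$ the cube of side $R$ centred at $x$. Let ${\cal P}_x$ be the number of pairs in $B_x$ with $r_{kl}\leq r_*$. We call $x$ {\it regular} for a configuration if $\nu_{B_x}\geq c_1R$ and $\N_x\leq C_1R$.

{\bf Lemma 1.} {\it The constants $c_1$, $C_1$ and $r_*\geq1$ can be chosen so that, for $N-3\leq n\leq N$ and every $x$,}
\begin{gather}
\sum_kw(x_k-x)|\nabla_k|^2+R^{-2}\N_x\leq C(\E+R^{-1}),\label{1a}\\
n_x^r\leq C_r\,\E,\label{1b}\\
\one(x\text{ is not regular})\leq CR\,\E,\label{1c}\\
1\leq CR\,{\cal P}_x\one(\N_x\leq C_1R)+CR\,\E.\label{1d}
\end{gather}

{\it Proof.} Take $\theta=w(\cdot-x)/2$ in Eq.~(\ref{loc}). By the Schwarz inequality, the right side is at least $\frac12\sum\theta_k|\nabla_k|^2-CR^{-2}\N_x$ plus the interaction. Tile $\Lambda$ by cubes of side $R$, on each of which $\theta$ varies by a bounded factor. Apply Eq.~(\ref{box}) to the interaction and half of this kinetic term. For large $C'$, the cubes with $\nu_B\geq C'R$ yield more than twice their share of $CR^{-2}\N_x$. The share of all other cubes together is at most $C/R$. This proves Eq.~(\ref{1a}).

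For Eq.~(\ref{1b}), take $\theta=\zeta(y/R)/[2(r+y)]$, where $y$ is the distance to $x$. Since
\begin{equation}\label{green}
-\Delta\frac1{r+y}=\frac{2r}{y(r+y)^3},
\end{equation}
we have
\[
-\tfrac12\Delta\theta-\tfrac12|\nabla\theta|^2-C\rho\theta\geq cr^{-3}\one(y\leq r)-CR^{-1}y^{-2}\one(y\leq2R).
\]
By Hardy's inequality, the last term summed over the atoms is at most $C/R$ times the left side of Eq.~(\ref{1a}). It is therefore at most $C\E$, and Eq.~(\ref{1b}) follows.

For Eq.~(\ref{1c}), let $\eta,\bar\eta$ be smooth functions of $\N_x/R$ with $\eta^2+\bar\eta^2=1$. Choose $\eta=0$ for $\N_x\leq C_1R/2$ and $\eta=1$ for $\N_x\geq C_1R$. Their squared gradients are $O(R^{-3})$, so the IMS formula gives
\begin{equation}\label{ims}
\E[\eta\Phi]+\E[\bar\eta\Phi]\leq2\E[\Phi].
\end{equation}
For large $C_1$, Eq.~(\ref{1a}) applied to $\eta\Phi$ gives $\|\eta\Phi\|^2\leq CR\,\E[\Phi]$.

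To exclude a shortage of atoms, we add atoms to the system. Let $\varphi$ be the Dirichlet ground state of the cube of side $R/2$ centred at $x$, with a fixed spin, so that $\|\nabla\varphi\|^2\leq\mu_-/2$. Let $\hat a$ now annihilate $\varphi$. Put $\tilde\nu=\sum_kg^2((x_k-x)/R)\leq\nu_{B_x}$, where $0\leq g\leq1$ is smooth, supported in $[-\frac12,\frac12]^3$, and equal to $1$ on $[-\frac13,\frac13]^3$. For normalized $\Phi$ and $\alpha>0$, the state $e^{\alpha(\hat a^\dagger-\hat a)}\Phi$ has energy at most
\[
H_n[\Phi]+\alpha^2\big(\mu_-/2+CR^{-3}\tilde\nu[\Phi]+CR^{-3}\alpha^2\big).
\]
Its particle number $n'$ has mean $n+\alpha^2$ and variance at most $\alpha^2(2\tilde\nu[\Phi]+1)$. We also have
\[
E_{n'}-E_n\geq\mu_-(n'-n)-C\rho\,(n-n')_+,\qquad(n-n')_+\leq\frac{(n'-n-\alpha^2)^2}{4\alpha^2}.
\]
Hence the same energy is at least $E_n+\mu_-\alpha^2-C\rho(\tilde\nu[\Phi]+1)$. Taking $\alpha^2$ to be a small multiple of $R$, we obtain $\E+CR^{-2}\tilde\nu\geq c/R$. Apply this to $\Phi$ multiplied by a cutoff that equals $1$ for $\tilde\nu\leq c_1R$ and $0$ for $\tilde\nu\geq2c_1R$. Such a cutoff also obeys Eq.~(\ref{ims}). For small $c_1$, this completes the proof of Eq.~(\ref{1c}).

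Finally, apply Eq.~(\ref{box}) to the potential $\one(|x|\leq1)$ and rescale lengths by $r_*$. This gives
\[
\sum_k\one(x_k\in B_x)|\nabla_k|^2+r_*^{-2}{\cal P}_x\geq c\,r_*R^{-1}\one(x\text{ is regular}),
\]
with $c$ independent of $r_*$. Insert Eqs.~(\ref{1a}) and (\ref{1c}) and fix $r_*$ large. The result is $1\leq CR{\cal P}_x+CR\,\E$. Applying it to $\bar\eta\Phi$ and adding the bound on $\|\eta\Phi\|^2$ gives Eq.~(\ref{1d}). $\square$

\section{Energy cost of antisymmetric pairs}

A pair that is antisymmetric in spin is also antisymmetric in its coordinates. We show that such pairs raise the energy of the spinless gas in proportion to their number. Write $w_{ij}=w(x_i-x_j)$ and
\[
O_A=\sum_{i\neq j}\one(r_{ij}\leq AR,\ \N_{x_i}\leq AR)\,P_{ij}.
\]
Here and throughout this section, $\N_x$ counts all $N$ atoms.

{\bf Lemma 2.} {\it For every $A\geq1$ and $\delta>0$, on the space of $N$ bosons with spin,}
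\begin{equation}\label{stiff}
O_A\leq\delta\sum_{i\neq j}w_{ij}P_{ij}+C_{A,\delta}R^3(H^0-E^0).
\end{equation}

{\it Proof.} In this proof $c$ and $C$ may depend on $A$, but not on the parameters $\delta,\sigma,\Gamma,\omega$. Tile $\Lambda$ by cubic cells $B$ of side $b\in[100AR,200AR]$ with centres $z_B$. Let $B'$ and $B''$ be the concentric cubes of sides $b/2$ and $b/4$. Choose $\one_{B''}\leq\chi_B\leq\one_{B'}$ with $|\nabla\chi_B|\leq C/R$, and put $A'=Ae^{200A}$.

An {\it edge} $e$ consists of a cell $B$ and an unordered pair of labels $\{i,j\}$. We set $P_e=P_{ij}$ and
\[
\alpha_e=\chi_B(x_i)\chi_B(x_j)\,\zeta\big(\N_{z_B}/(A'R)\big),\qquad\beta_e=\one(x_i,x_j\in B,\ \N_{z_B}\leq3A'R).
\]
Then $\alpha_e\leq\beta_e$, and for every label $i$,
\begin{equation}\label{degree}
\sum_{e\ni i}\beta_e\leq CR.
\end{equation}
Let $s=\sigma/R$ with $\sigma\leq1$. We shall find $\sigma$ and $\Gamma$, independent of $R$ and $L$, such that
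\begin{equation}\label{claim}
H^0-\Gamma sR^{-2}D\geq E^0,\qquad D=\sum_e(\alpha_e^2-\delta\beta_e)P_e.
\end{equation}
Averaged over translations of the tiling, $\sum\alpha_e^2P_e$ is at least $cO_A$, while $\sum\beta_eP_e\leq C\sum w_{ij}P_{ij}$. Since $\delta$ is arbitrary, Eq.~(\ref{claim}) implies the lemma.

Suppose that the operator on the left of Eq.~(\ref{claim}) has a bosonic ground state $\Xi$ with energy $E<E^0$.

{\it Marking the pairs.} A {\it matching} $\M$ is a set of edges with disjoint label pairs. Its labels are called marked, and an edge with no marked label is called free. Define
\[
\Phi_\M=s^{|\M|/2}\alpha_\M P_\M\Xi,\qquad\alpha_\M=\prod_{e\in\M}\alpha_e,\qquad P_\M=\prod_{e\in\M}P_e.
\]
Each $\Phi_\M$ is bosonic in the unmarked atoms. With $\sum_{\M,e}$ running over all matchings and their free edges, put
\[
d=\sum_{\M,e}\|\alpha_eP_e\Phi_\M\|^2,\qquad d'=\sum_{\M,e}\|\beta_eP_e\Phi_\M\|^2.
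\]
Note that $\sum_\M|\M|\,\|\Phi_\M\|^2=sd$. Since $P_\M$ commutes with $H^0$, the eigenvalue equation gives
\begin{equation}\label{tilt}
(H^0-E)[\Phi_\M]=s^{|\M|}\Big\{\big\||\nabla\alpha_\M|P_\M\Xi\big\|^2+\Gamma sR^{-2}\re\langle\alpha_\M^2P_\M\Xi,D\Xi\rangle\Big\}.
\end{equation}

We claim that $|\nabla\alpha_\M|^2\leq CR^{-2}\sum_{e\in\M}\beta_e\alpha_{\M\setminus e}^2$. For the derivatives of the factors $\chi_B$ this holds because the labels are distinct. The derivatives of the factors $\zeta$ contribute at most $CR^{-2}\sum_{e\in\M}\beta_ew(x_k-z_B)\alpha_{\M\setminus e}$ to $|\nabla_k\alpha_\M|$. The claim then follows from the Schwarz inequality and the bounds
\[
\sum_{e\in\M}\beta_ew(x_k-z_B)\leq CR,\qquad\beta_e\sum_kw(x_k-z_B)\leq CR.
\]
Thus the first term in Eq.~(\ref{tilt}) sums to at most $CsR^{-2}d'$.

In the second term, fix an edge $e$ of $D$. Write $\M=\M_0\cup\M_1$, where $\M_1$ consists of the at most two edges sharing a label with $e$. Apart from the factor $\Gamma sR^{-2}$, the contribution is
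\[
s^{|\M_1|}\re\big\langle\alpha_{\M_1}^2P_{\M_1}\Phi_{\M_0},(\alpha_e^2-\delta\beta_e)P_e\Phi_{\M_0}\big\rangle.
\]
The terms with empty $\M_1$ sum to $d-\delta d'$. Otherwise choose $e'\in\M_1$. Assuming $\delta\leq1$, we bound the integrand by
\[
s^{|\M_1|}\beta_e\prod_{e''\in\M_1}\beta_{e''}\,\big(|P_e\Phi_{\M_0}|^2+|P_{e'}\Phi_{\M_0}|^2\big).
\]
Both $e$ and $e'$ are free for $\M_0$. By Eq.~(\ref{degree}), these terms sum to at most $C(sR+s^2R^2)d'\leq C\sigma d'$. As $E<E^0$, we obtain the strict inequality
\begin{equation}\label{up1}
\sum_\M(H^0-E^0)[\Phi_\M]<sR^{-2}\big[Cd'+\Gamma(d-\delta d'+C\sigma d')\big].
\end{equation}

{\it Filling the nodes.} Choose a normalized real function $\varphi_B$ supported in $B$, with $|\varphi_B|\leq CR^{-3/2}$, $\|\nabla\varphi_B\|^2\leq CR^{-2}$, and $\varphi_B\geq cR^{-3/2}$ on $B'$. We put every marked atom into the orbital of its cell:
\[
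\tilde\Phi_\M(X;Y)=\Phi_\M(X^Y)\prod_{i\ {\rm marked}}\varphi_{B(i)}(x_i).
\]
Here $X=(x_1,\dots,x_N)$, and $X^Y$ is $X$ with the marked coordinates replaced by the variables $Y$. These variables are integrated over in norms, while $H^0$ acts on $X$ only.

This substitution preserves the norm, the kinetic energy of the unmarked atoms and their mutual interaction. The former interaction of the marked atoms was nonnegative. The new kinetic and potential energy of each marked atom is at most $CR^{-2}$. Indeed, its cell and the adjacent cells contain at most $CR$ atoms, and each of them contributes at most $CR^{-3}$. Let $T$ be the former kinetic energy of the marked atoms, summed over $\M$. Then Eq.~(\ref{up1}) gives
\begin{equation}\label{up2}
T+\sum_\M(H^0-E^0)[\tilde\Phi_\M]<sR^{-2}\big[Cd+Cd'+\Gamma(d-\delta d'+C\sigma d')\big].
\end{equation}

{\it Lower bound.} With $u=\ln\Psi_0$, integration by parts gives
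\[
(H^0-E^0)[\Phi]=\sum_k\|(\nabla_k-\nabla_ku)\Phi\|^2
\]
for a function $\Phi$ of any symmetry. Fix $\M$, a free edge $e=(B,\{i,j\})$, and all variables except $(x_i,x_j)\in B\times B$. Put $G=P_e\tilde\Phi_\M$ and $g=\alpha_e(X^Y)G$. Under $x_i\leftrightarrow x_j$, the function $G$ is odd and $u$ is even.

The left side of Eq.~(\ref{up2}) is at least the sum over $\M,e$, integrated over the fixed variables, of
\begin{equation}\label{three}
s\|\nabla g\|^2+s\|g\|^2\,\|(\nabla-\nabla u)(\varphi_B\otimes\varphi_B)\|^2+\frac cR\,\|\beta_e(\nabla-\nabla u)G\|^2.
\end{equation}
Gradients and norms here refer to $(x_i,x_j)$. The first term comes from $T$. The second comes from the marked atoms $i,j$ in $\tilde\Phi_{\M\cup e}$. The third comes from the unmarked atoms $i,j$ in $\tilde\Phi_\M$, whose contributions are shared among the edges by Eq.~(\ref{degree}).

If $g\not\equiv0$, then $\beta_e=1$ on all of $B\times B$, because moving two atoms changes $\N_{z_B}$ by at most $2$. Furthermore,
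\[
\|(\nabla-\nabla u)(\varphi_B\otimes\varphi_B)\|^2\geq cR^{-6}\|\nabla u\|^2_{B'\times B'}-CR^{-2}.
\]
Rescale $B'\times B'$ to a unit cube and apply Eq.~(\ref{node}) of the Appendix. Since $c/R=cs/\sigma$, for any $\omega$ the expression (\ref{three}) is at least $\omega sR^{-2}\|g\|^2$ once $\sigma$ is small enough, depending on $\omega$. Therefore
\[
\omega d<Cd+Cd'+\Gamma(d-\delta d'+C\sigma d').
\]
Choose $\Gamma=2C/\delta$ and $\omega=C+\Gamma$, and then a sufficiently small $\sigma\leq\delta/(2C)$. The last inequality is then false, which proves Eq.~(\ref{claim}). $\square$

\section{The ground state structure}

Let $\Psi$ be any normalized ground state of $H_N$, and write $\langle X\rangle=X[\Psi]$. We set $G_{ij}=Q_{ij}^{1/2}\Psi$ and
\[
\D=\sum_{i\neq j}\langle w_{ij}Q_{ij}\rangle,\qquad M=\D/R^3,\qquad m(\ell)=\sum_{i\neq j}\langle\one(r_{ij}\leq\ell)Q_{ij}\rangle.
\]
Thus $Q_{12}\Psi=0$ if and only if $M=0$. From $E_N\leq E^0$ and (Q1),
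\begin{equation}\label{apriori}
\langle H^0-E^0\rangle\leq Cm(1).
\end{equation}
When two or three atoms are singled out, $\E$ acts on the remaining ones. Lemma 1 is then applied to the remaining atoms, with the coordinates of the selected atoms held fixed.

{\bf Distribution of misaligned pairs.} Let $t$ run over the ordered pairs $(i,j)$, or over the ordered triples $(i,j,k)$, of distinct labels. Put $G_t=G_{ij}$, and let $\nabla_t$ be the gradient in the coordinates of $t$.

{\bf Lemma 3.} {\it There is $\kappa>0$ such that, for every positive symmetric function $\theta$ of these coordinates with $|\nabla\ln\theta|\leq\kappa$,}
\begin{equation}\label{schr}
\sum_t\int\Big(\theta_t|\nabla_tG_t|^2+\tfrac12\nabla_t\theta_t\cdot\nabla_t|G_t|^2\Big)+\tfrac12\sum_t\E[\sqrt{\theta_t}\,G_t]\leq CR^{-2}\sum_t\int\theta_t|G_t|^2.
\end{equation}

{\it Proof.} We expand $\sum_t\re\langle\theta_tQ_{ij}\Psi,(H_N-E_N)\Psi\rangle=0$. The kinetic energy of the atoms in $t$ gives the first sum in Eq.~(\ref{schr}). The Hamiltonian of the other atoms, minus $E_N$, is at least $\E-CR^{-2}$. It remains to treat the interactions $V_{kl}$ with $\{k,l\}$ meeting $t$.

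If $\{i,j\}$ contains both or neither of $k,l$, then $Q_{ij}$ commutes with $V_{kl}$ and the term is nonnegative. Otherwise we combine $t$ with the tuple $t'$ obtained by exchanging the labels $k$ and $l$. Let $j$ denote their common partner. The two terms add up to $\re\langle\Psi,(\bar\theta Q_++\hat\theta Q_-)V_{kl}\Psi\rangle$, where
\[
Q_\pm=Q_{kj}\pm Q_{lj},\qquad\bar\theta=(\theta_t+\theta_{t'})/2,\qquad\hat\theta=(\theta_t-\theta_{t'})/2.
\]
By (Q2) and the Schwarz inequality in spin space, at every configuration,
\[
|(\Psi,Q_-V_{kl}\Psi)|^2\leq(\Psi,Q_+\Psi)(\Psi,Q_+V_{kl}^2\Psi)\leq C(\Psi,Q_+\Psi)(\Psi,Q_+V_{kl}\Psi).
\]
Hence the integrand is at least $-C(\hat\theta^2/\bar\theta)\one(r_{kl}\leq1)(\Psi,Q_+\Psi)$. If both $k$ and $l$ belong to $t$, then $\hat\theta=0$ by symmetry. In any case $|\hat\theta|\leq C\kappa\bar\theta$ for $r_{kl}\leq1$. The sum of all interaction terms is therefore at least
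\[
-C\kappa^2\sum_t(n^1_{x_i}+n^1_{x_j})[\sqrt{\theta_t}\,G_t],
\]
where only atoms outside $t$ are counted. For small $\kappa$, Eq.~(\ref{1b}) absorbs this into half of the term with $\E$. $\square$

We apply Lemma 3 three times. First, $\theta=w_{ij}$ and the Schwarz inequality give
\begin{equation}\label{3a}
\sum_{t=(i,j)}\Big(\int w_{ij}|\nabla_tG_t|^2+\E[\sqrt{w_{ij}}\,G_t]\Big)\leq CR^{-2}\D.
\end{equation}
By Hardy's inequality, it follows that $\sum\langle r_{ij}^{-2}\one(r_{ij}\leq2R)Q_{ij}\rangle\leq CR^{-2}\D$.

Second, take $\theta=\zeta(r_{ij}/R)/(\ell+r_{ij})+w_{ij}/R$. It is admissible for $\ell_0\leq\ell\leq R$, with $\ell_0$ a large constant. By the last two bounds, the right side of Eq.~(\ref{schr}) and the terms with derivatives of $\zeta$ or $w$ are $O(M)$. Integration by parts and Eq.~(\ref{green}) give
\begin{equation}\label{3b}
m(\ell)\leq C\ell^3M,\qquad\ell_0\leq\ell\leq R.
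\end{equation}

Third, for triples let $y^2=(r_{ij}^2+r_{ik}^2+r_{jk}^2)/3$. Take $\theta=(\ell_0+y)^{-3}e^{-3y/R}$ and $Z_t=\sqrt{\theta_t}\,G_t$. Equation (\ref{schr}) implies
\[
\sum_t\|\nabla_tZ_t\|^2\leq\sum_t\int\big(|\nabla\ln\sqrt{\theta_t}|^2+CR^{-2}\big)|Z_t|^2\leq\sum_t\int\big(3y^{-2}\one(y\leq R)+CR^{-2}\big)|Z_t|^2.
\]
For $y\leq2R$, the variable $y$ is the radius in the six relative coordinates. Hardy's inequality in six dimensions, localized to this region, gives $|\nabla_t|^2\geq4y^{-2}\one(y\leq R)-CR^{-2}$. Consequently,
\[
\sum_t\int y^{-2}\one(y\leq R)|Z_t|^2\leq CR^{-2}\sum_t\|Z_t\|^2.
\]
For small $c$, the part $y\leq cR$ of the right side is absorbed by the left side. Elsewhere $\theta_t\leq CR^{-3}w_{ij}w_{ik}$. Equations (\ref{1a}) and (\ref{3a}) give $\sum_t\langle w_{ij}w_{ik}Q_{ij}\rangle\leq CR\,\D$. Thus, for every fixed $\ell$,
\begin{equation}\label{3c}
\sum_{t=(i,j,k)}\langle\one(r_{ij}\leq\ell,\ r_{ik}\leq\ell)\,Q_{ij}\rangle\leq C_\ell M/R.
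\end{equation}

{\bf Reduction to short distances.} We next show that misalignment on the scale $R$ forces misalignment within the fixed distance $r_*$.

{\bf Lemma 4.} $M\leq Cm(r_*)$.

{\it Proof.} Let $z$ be the midpoint of the shortest segment joining $x_i$ and $x_j$. By Eqs.~(\ref{1c}) and (\ref{3a}), the configurations in which one of $x_i,x_j,z$ is not regular contribute at most $C\D/R$ to $\D$. In the other configurations, (Q3) gives
\[
Q_{ij}\leq\frac CR\sum_{k\neq i,j}\one(x_k\in B_z)(Q_{ik}+Q_{kj}).
\]
For fixed $i,k$, the point $x_j$ lies within $CR$ of $2x_k-x_i$. As $x_j$ is regular, there are at most $CR$ possible labels $j$. If $r_{ij}>A_0R$, then also $w_{ij}\leq e^{1-A_0/2}w_{ik}$. The term $Q_{kj}$ is treated symmetrically. These pairs therefore contribute at most $Ce^{-A_0/2}\D$. Fixing $A_0$ large, we obtain $\D\leq2m(A_0R)$.

Now apply Eq.~(\ref{1d}) with $x=x_i$ to $G_{ij}$. By Eq.~(\ref{3a}), the term with $\E$ gives $O(\D/R)$. Hence
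\begin{equation}\label{four}
\D\leq CR\sum_{i,j,k,l}\langle I_{ijkl}Q_{ij}\rangle\leq CR\sum_{i,j,k,l}\langle I_{ijkl}(Q_{kl}+P_{ik}+P_{jl})\rangle,
\end{equation}
where (Q3) was used twice. The labels are distinct, and $I_{ijkl}$ is the indicator of the conditions
\[
r_{ij}\leq A_0R,\qquad x_k,x_l\in B_{x_i},\qquad r_{kl}\leq r_*,\qquad\N_{x_i}\leq C_1R+2.
\]
From here on $\N_x$ again counts all atoms. For given $k,l$ there are at most $CR^2$ choices of $i,j$. The term $Q_{kl}$ thus contributes at most $CR^3m(r_*)$.

For the other two terms, put
\[
\xi_{ij}=\zeta\big(r_{ij}/(AR)\big)\,\zeta\big(\N_{x_i}/(AR)\big),\qquad Y_{ij}=\xi_{ij}P_{ij}\Psi.
\]
We fix $A$ so large that $I_{ijkl}=1$ implies $\xi_{ik}=\xi_{jl}=1$. In the term $P_{ik}$, the sums over $j$ and $l$ give at most $CR\,n^{r_*}_{x_k}$. The term $P_{jl}$ is analogous. By Eq.~(\ref{1b}), these terms contribute at most $CR^2\sum\E[Y_{ij}]$ to Eq.~(\ref{four}).

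Let $W_{ij}=\sum_{k\neq i,j}(V_{ik}+V_{jk})$. Since $H_N-W_{ij}$ commutes with $P_{ij}$, the eigenvalue equation gives
\[
(H_N-W_{ij}-E_N)[Y_{ij}]=\big\||\nabla\xi_{ij}|P_{ij}\Psi\big\|^2-\re\langle\xi_{ij}^2P_{ij}\Psi,W_{ij}\Psi\rangle.
\]
The left side is at least $(\E-CR^{-2})[Y_{ij}]$, and $|\nabla\xi_{ij}|^2\leq CR^{-2}$. In the last term write $V_{ik}=v+(V_{ik}-v)$. The scalar part is nonpositive. By (Q1), the integrand of the other part is at most
\[
\one(r_{ik}\leq1)\big(\epsilon|Y_{ij}|^2+C\epsilon^{-1}\xi_{ij}^2|G_{ik}|^2\big),
\]
and likewise for $V_{jk}$. For a small fixed $\epsilon$, the first summand is absorbed by Eq.~(\ref{1b}). Both $\sum_j\xi_{ij}^2$ and $\sum_i\xi_{ij}^2$ are at most $CR$. We conclude that
\[
\sum_{i\neq j}\E[Y_{ij}]\leq CR^{-2}\langle O_{2A}\rangle+CR\,m(1).
\]
Altogether, $\D\leq CR^3m(r_*)+C\langle O_{2A}\rangle$. Lemma 2 and Eq.~(\ref{apriori}) give $\langle O_{2A}\rangle\leq\delta\D+C_\delta R^3m(1)$. A small $\delta$ finishes the proof. $\square$

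{\bf Pair function at contact.} At short distances the misaligned pairs follow the two-body scattering solutions, with a small {\it relative} error. Let $\sum'_S$ denote the sum over the even $S$ with $q_S>0$.

{\bf Lemma 5.} {\it Let $\epsilon>0$ and let $\rho$ be small enough. If $Q_{12}\Psi\neq0$, there are numbers $\gamma_S\geq0$ with $\sum'_S\gamma_S>0$ such that, for all real even functions $|U_S|\leq\one(|x|\leq1)$,}
\begin{equation}\label{contact}
\Big|\sum\nolimits'_S\Big(\sum_{i\neq j}\langle U_S(x_i-x_j)\Pi^S_{ij}\rangle-\gamma_S\int U_S\psi_S^2\Big)\Big|\leq\epsilon\sum\nolimits'_S\gamma_S.
\end{equation}

{\it Proof.} Write $x_{1,2}=z\pm r/2$. For every $S$ with $q_S>0$, regard
\[
\Phi_S(r)=\sqrt{N(N-1)}\,\Pi^S_{12}\Psi
\]
as a function of $r$ with values in the Hilbert space of all other variables. Then $m(\ell)=\sum_Sq_S\int_{|r|\leq\ell}\|\Phi_S\|^2$. The eigenvalue equation reads
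\begin{gather*}
(-2\Delta_r+V_S+{\cal K})\Phi_S=F_S,\qquad{\cal K}=-\tfrac12\Delta_z+H_{N-2}-E_{N-2}\geq0,\\
F_S=(E_N-E_{N-2})\Phi_S-\sqrt{N(N-1)}\,\Pi^S_{12}W_{12}\Psi.
\end{gather*}
By (Q1), $|\Pi^S_{12}V_{1k}\Psi|^2\leq C\one(r_{1k}\leq1)(|G_{12}|^2+|G_{1k}|^2)$, and similarly for $V_{2k}$. Pair $F_S$ with a test vector and use the Schwarz inequality in the sum over $k$. Equation (\ref{1b}) gives $n^1_{x_1}+n^1_{x_2}\leq C({\cal K}+1)$. With Eqs.~(\ref{3b}) and (\ref{3c}) we obtain
\[
\int_{|r|\leq\ell}\|({\cal K}+1)^{-1/2}F_S\|^2\leq C_\ell M/R.
\]

Let $c_S\psi_S(r)$ be the orthogonal projection of $\Phi_S$ onto $\psi_S$ in the ball $|r|\leq r_*$. For odd $S$ the function $\Phi_S$ is odd in $r$, so the vector $c_S$ vanishes. Expand in eigenvectors of ${\cal K}$ and apply Eq.~(\ref{liou}) of the Appendix to each component. For any $\epsilon'>0$ and a suitable $\ell$, Eq.~(\ref{3b}) gives
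\[
\sum_{q_S>0}\int_{|r|\leq r_*}\|\Phi_S-c_S\psi_S\|^2\leq(C\epsilon'+C_\ell/R)M\leq C\epsilon'm(r_*).
\]
The last step uses Lemma 4 and the smallness of $\rho$. Lemma 4 also shows that $m(r_*)>0$. Set $\gamma_S=\|c_S\|^2$. For small $\epsilon'$, the sum $\sum'_S\gamma_S$ is comparable to $m(r_*)$, and the left side of Eq.~(\ref{contact}) is at most $C\sqrt{\epsilon'}\,m(r_*)$. $\square$

We can now prove the Theorem.

{\bf SU(3) symmetric gas and its analogues.} Take $V_{ij}=v(1-P_{ij})$ and $Q=P$. The sum $\sum'_S$ is then empty, so Lemma 5 forces $P_{12}\Psi=0$ for every ground state. This proves part (b) when the odd potentials vanish. Restoring them adds a nonnegative operator that annihilates all these ground states. The ground state energy and the ground space remain the same, and part (b) follows.

{\bf Ferromagnetic state.} Now use the choice (\ref{Q}). We join the given interaction to one covered by part (b). Keep $v$ and the odd potentials fixed, and for even $S<2f$ put
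\[
V_S^\tau=\lambda_S(\tau)\big[(1-\tau)v+\tau V_S\big],\qquad0\leq\tau\leq1.
\]
We choose $\lambda_S(\tau)$ so that the scattering length of $V_S^\tau$ is $(1-\tau)a_{2f}+\tau a_S$.

By Eq.~(\ref{a}), the scattering length is concave in the potential, and its variation is $8\pi\,\delta a=\int\delta V\,\psi^2$. Hence $\lambda_S(\tau)\in(0,1]$ exists, equals $1$ at both ends, and is continuously differentiable by the implicit function theorem. Moreover,
\[
\int(\partial_\tau V_S^\tau)(\psi_S^\tau)^2=8\pi(a_S-a_{2f}).
\]
These potentials form a compact family in the supremum norm, and their integrals are bounded away from zero. All the preceding estimates are therefore uniform in $\tau$.

Let $H(\tau)$ be the resulting Hamiltonian and $E(\tau)$ its lowest eigenvalue, which is continuous in $\tau$. Part (b) gives $E(0)=E^0$. Under the assumption of part (a), Lemma 5 with a small fixed $\epsilon$ shows that
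\begin{equation}\label{FH}
\langle\partial_\tau H(\tau)\rangle>0\quad\text{in every ground state of }H(\tau)\text{ with }Q_{12}\Psi\neq0.
\end{equation}

Suppose that $H(1)$ has a ground state with $Q_{12}\Psi\neq0$. If $\min_\tau E(\tau)=E^0$, put $\tau_*=1$. Otherwise let $\tau_*$ be a point of minimum; all ground states there have $Q_{12}\Psi\neq0$, because $E(\tau_*)<E^0$. In both cases $\tau_*>0$ minimizes $E(\tau)$, and $H(\tau_*)$ has a ground state obeying Eq.~(\ref{FH}). Using it as a trial state at a slightly smaller $\tau$ gives $E(\tau)<E(\tau_*)$. This contradiction proves part (a).

{\bf Loss of saturation.} Under the assumption of part (c), the sign in Eq.~(\ref{FH}) is reversed. By part (b), $H(0)$ has the ground state $\Psi_0\otimes|0,\dots,0\rangle$, in which all spin projections are zero and $Q_{12}\Psi\neq0$. Hence $E(\tau)<E^0$ for small $\tau>0$. At a minimum point of $E(\tau)$, all ground states thus have $Q_{12}\Psi\neq0$. This point must be $\tau=1$, since otherwise increasing $\tau$ would lower the energy. So $E(1)<E^0$, whereas every state of total spin $fN$ has energy at least $E^0$. This completes the proof of the Theorem. $\square$

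{\bf Magnetic field and thermodynamics.} In cases (a) and (b), add the Zeeman term $-h\sum_iS_i^z$ with any $h>0$. The state $\Psi_0\otimes|f,\dots,f\rangle$ minimizes both parts of the Hamiltonian. It is the unique ground state, with energy $E^0-hfN$. For $f=1$ the spin density is exactly $\rho$, and the quadrupole tensor of Ref.~\cite{PPS} is exactly $\rho\,{\rm diag}(-1/3,-1/3,2/3)$. These are the Bogoliubov expressions with the total density in place of the condensate density. For $J=K$, the quadrupolar state $\Psi_0\otimes|0,\dots,0\rangle$ is an exact eigenstate lying higher by $hN$.

By Eq.~(\ref{UJK}), part (b) covers $-3U(x)/4\leq J(x)\leq3U(x)/8$, provided $v\not\equiv0$. This includes purely antiferromagnetic exchange, whose Fourier transform obeys $J({\bf p})<J(0)$ for all ${\bf p}\neq0$. Thus the condition $J({\bf p})>J(0)$ imposed in Ref.~\cite{PPS} is not needed at low density. For $J\neq K$, the zero-field Bogoliubov condition $K(0)>J(0)$ on the Fourier transforms \cite{Bul1} is the Born approximation to $a_0>a_2$.

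Finally, in cases (a) and (b) every result on the spinless ground state carries over without error. For bounded, nonnegative, radial potentials of finite range, the spinless energy obeys the Lee--Huang--Yang formula \cite{YY,FS,Basti}. Hence, with $a=a_{2f}$,
\[
\lim_{L\to\infty}\frac{E_N}{L^3}=4\pi a\rho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big].
\]
Since $E_N=E^0$, the channels $S<2f$ contribute to no higher order either.

\section{Conclusion}

We have shown that the ferromagnetism of a dilute spinor Bose gas is exactly saturated, uniformly in the volume and without a sign condition on the exchange interaction. For spin 1, saturation holds if $a_0>a_2$ and fails if $a_0<a_2$. For the SU(3) symmetric interaction, the ground states form the fully symmetric multiplet of dimension $(N+1)(N+2)/2$. In the ferromagnetic state, the spin and quadrupole couplings affect the ground state only through the combination $U+J+K/3$.

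The proof gives no numerical value of $\rho_0$ and does not cover hard cores or attractive potentials. It leaves open the borderline $a_0=a_2$ with $V_0\neq V_2$, and it does not identify the ground state for $a_0<a_2$. For $f\geq2$, the cases in which the differences $a_S-a_{2f}$ have mixed signs also remain open.

\appendix
\section{Three auxiliary inequalities}

{\bf Energy in a cube.} We prove Eq.~(\ref{box}). Consider first two atoms in a Neumann cube of side $b\geq4$. In an odd channel the orbital function has mean zero, so its energy is at least $\pi^2/b^2$. In an even channel, write $\psi=\bar\psi+\psi'$, where $\bar\psi$ is the mean. The Poincar\'e inequality and the Sobolev inequality in $x_1$ give
\[
b^{-2}\|\psi'\|^2+\int\one(r_{12}\leq1)|\psi'|^2\leq C\|\nabla\psi\|^2.
\]
Hence
\[
cb^{-3}\|\bar\psi\|^2\leq\int V_S|\bar\psi|^2\leq2\int V_S|\psi|^2+C\|\nabla\psi\|^2.
\]
The two-body energy is thus at least $cb^{-3}$. By grouping atoms into disjoint pairs, the energy of $\nu$ atoms is at least $c(\nu-1)b^{-3}$.

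Now divide $B$ into $p^3$ equal cubes and discard the interaction between them. This gives the lower bound $c(\nu_B-p^3)p^3/\ell^3$. The choice $p=\min(\lfloor(\nu_B/2)^{1/3}\rfloor,\lfloor\ell/4\rfloor)$ proves Eq.~(\ref{box}).

{\bf Cost of a node.} Let $\Omega=[0,1]^3\times[0,1]^3$, and let $y\mapsto\bar y$ exchange the two factors. Let $u\in C^1(\Omega)$ be real with $u(\bar y)=u(y)$. Let $G,g\in H^1(\Omega)$ be vector valued, with $G(\bar y)=-G(y)$ and $|g|\leq|G|$. For every $\omega>0$ there is $C_\omega$, independent of these functions and of the number of components, such that
\begin{equation}\label{node}
\omega\|g\|^2\leq\|\nabla g\|^2+\|g\|^2\|\nabla u\|^2+C_\omega\|(\nabla-\nabla u)G\|^2.
\end{equation}

Suppose otherwise. Then there is a sequence with $\|g\|=1$, $\|\nabla g\|^2+\|\nabla u\|^2\leq\omega$, and $\|(\nabla-\nabla u)G\|\to0$. We may assume that $u$ has mean zero, so that it is bounded in $H^1$. Put $F=e^{-u}G$, for which $\nabla F=e^{-u}(\nabla-\nabla u)G$.

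Take independent uniform points $x,y\in\Omega$, and join them by changing one coordinate at a time. Each of the six segments lies on a uniformly distributed line parallel to an axis. By the one-dimensional Sobolev inequality, the supremum of $u^2$ on each line has bounded expectation. The integral of $|(\nabla-\nabla u)G|^2$ along the line tends to zero in expectation. Therefore $F(x)-F(y)\to0$ in probability.

The same holds for $F(x)-F(\bar y)=F(x)+F(y)$. Thus $F\to0$ in measure. Since $u$ is bounded in $L^2$, also $G\to0$ and $g\to0$ in measure. But $|g|$ is bounded in $L^3(\Omega)$ by the Sobolev inequality, so $\|g\|\to0$. This contradiction proves Eq.~(\ref{node}).

{\bf Local form of a pair function.} Let $V$ range over a family of nonnegative radial potentials of range one that is compact in the supremum norm. Let $\psi_V$ be the scattering solution, and $\|\cdot\|_\ell$ the $L^2$ norm on the ball of radius $\ell$. For every $\epsilon>0$ and all sufficiently large $\ell$, any solution of $(-2\Delta+V+k)\phi=F$ in this ball, with any $k\geq0$, satisfies
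\begin{equation}\label{liou}
\min_{c\in\mathbb C}\|\phi-c\psi_V\|_{r_*}^2\leq\epsilon\,\ell^{-3}\|\phi\|_\ell^2+\frac{C_\ell}{k+1}\|F\|_\ell^2.
\end{equation}

The solution with zero boundary values has norm at most $C_\ell\|F\|_\ell/(k+1)$. Subtracting it, we may assume $F=0$. Then $|\phi|$ is subharmonic, so $|\phi|^2\leq C\ell^{-3}\|\phi\|_\ell^2$ on the ball of radius $\ell/2$.

If the claim failed, there would be a sequence of solutions with $\ell\to\infty$, bounded by $1$ on these smaller balls, for which the left side of Eq.~(\ref{liou}) stays away from zero. Testing the equation against $\phi$ times a squared cutoff gives $k\|\phi\|_{r_*}^2\leq C$, so $k$ stays bounded. Along a subsequence, $k$ and $V$ converge. By elliptic regularity, $\phi$ converges locally uniformly to a bounded solution on $\mathbb R^3$.

If the limiting $k$ is positive, then $(-2\Delta+k)|\phi|\leq0$, and convolution with the Yukawa kernel gives $\phi=0$. If $k=0$, then $\phi+(-2\Delta)^{-1}V\phi$ is bounded and harmonic, hence equal to a constant $c$. The function $|\phi-c\psi_V|$ is then subharmonic and vanishes at infinity, so it is zero. In both cases the left side of Eq.~(\ref{liou}) tends to zero, a contradiction.

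\end{document}
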